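# Exact order types for Skolem's exponential functions, in one and several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** The functions built from $1$ and $x$ by addition, multiplication and exponentiation are well ordered by eventual domination. We determine the exact order type below every finite exponential tower: below a tower of $n$ twos topped by $x$, it is a tower of $n+1$ omegas. We also compute the order types for which Berarducci–Mamino and Weiermann gave upper bounds. For instance, the order type below $2^{x^x}$ is $\omega^{\omega^{\omega^3}}$. We then solve Skolem's problem in $k$ variables: along any nonprincipal ultrafilter the order type is one of $\varepsilon_0,\dots,\varepsilon_{k-1}$, and all these values occur.

## 1. Introduction

Let $\mathrm{Sk}$ be the least set of functions on the positive integers that contains $1$ and $x$ and is closed under $f+g$, $fg$ and $f^g$. Eventual domination orders $\mathrm{Sk}$ totally (Hardy [H]), and this is a well-order (Ehrenfeucht [E]). Write $o(h)$ for the order type of $\{f\in \mathrm{Sk}:f<h\}$. Put

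$$E_0(u)=u,\quad E_{n+1}(u)=2^{E_n(u)},\qquad \omega_0(\alpha)=\alpha,\quad \omega_{n+1}(\alpha)=\omega^{\omega_n(\alpha)},\quad \omega_n=\omega_n(1).$$

### Previous results

- Skolem [Sk] found a subset of type $\varepsilon_0$ and conjectured that $\mathrm{Sk}$ has type $\varepsilon_0$. Schmidt [Sc] proved the upper bound $\Gamma_0$. Levitz [L] lowered it to the least $\alpha$ with $\varepsilon_\alpha=\alpha$.
- Van den Dries and Levitz [DL] proved $o(2^{2^x})=\omega_3$. Dahn [Da] proved $o(2^{x^d})=\omega_2(2d-1)$ and $o(x^{x^d})=\omega_2(2d)$.
- Berarducci and Mamino [BM] proved $o(2^{n^x})\le\omega_{n+1}$ and $o(2^{x^x})\le\varepsilon_0$.
- In a preprint of September 2026, Weiermann [W] obtains $o(E_n(x^d))<\omega_{r_n}$ with $r_n=2+n(n+3)/2$, and deduces Skolem's conjecture. He also gives $o(2^{x^x})\le\omega_4$, $o(E_3(x))\le\omega_5$ and $o(E_3(x^d))<\omega_{10}$.

Beyond $2^{2^x}$, these results give only upper bounds for the initial segments.

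### New results

**Theorem A.**

1. $o(E_n(x))=\omega_{n+1}$ for all $n\ge0$.
2. $o(E_n(x^d))=\omega_{n+1}(2d)$ for $n,d\ge2$.
3. $o(E_n(x^{x^d}))=\omega_{n+2}(2d+1)$ for $n,d\ge1$.
4. $o(2^{n^x})=\omega^{\omega^{\omega^2\cdot(n-2)+\omega}}$ for $n\ge2$.

In particular,
$$o(2^{3^x})=\omega^{\omega^{\omega^2+\omega}},\qquad o(2^{x^x})=\omega^{\omega^{\omega^3}},\qquad o(2^{2^{2^x}})=\omega^{\omega^{\omega^\omega}}.$$
Part 1 extends the theorem of van den Dries and Levitz to all heights. It says that the isomorphism $\mathrm{Sk}\to\varepsilon_0$ preserves exponential height. By part 2, the optimal value of Weiermann's $r_n$ is $n+2$.

In several variables there are many ways of tending to infinity, and we treat them all. Let $a_1,\dots,a_k$ be positive infinite integers in an ultrapower of $\mathbb R$. Let $S(a_1,\dots,a_k)$ be the closure of $\{1,a_1,\dots,a_k\}$ under addition, multiplication and exponentiation. Two positive infinite elements have the same *level* if each is bounded by a finite iterate of $\exp$ applied to the other.

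**Theorem B.** *Suppose that $a_1,\dots,a_k$ lie in exactly $m$ levels. Then $S(a_1,\dots,a_k)$ has order type $\varepsilon_{j-1}$ for some $j$ with*
$$m\le j\le\min(k,2m).$$
*For given $1\le m\le k$, every such $j$ occurs.*

To order the $k$-variable Skolem functions along a nonprincipal ultrafilter on $\mathbb N_{>0}^k$, take the $a_i$ to be the coordinate functions, omitting any that are finite. The possible order types are therefore exactly $\varepsilon_0,\dots,\varepsilon_{k-1}$. If each variable grows faster than all towers in the preceding one, the type is $\varepsilon_{k-1}$.

The case $k=1$ is Skolem's conjecture. For $k\ge2$, I know of no earlier result beyond the general bounds of well-partial-order theory.

### Method

We show that every increasing sequence of Skolem functions is cofinal in a coset of a convex subgroup, and that these subgroups are generated by elements of one well-ordered monoid $D$. Let $\mu(P)$ be the supremum of the order types of the sets of archimedean classes of $D$ in windows $[w,wP]$. The central estimate is
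$$\mu(e^P)\le\omega^{(\mu(P)\cdot\omega)^2}.$$

The use of monotone subsequences and minimal counterexamples follows the proof of the discreteness theorem in [BM]. Estimates that are uniform in a reference function are also central to [W]. No result of [W] is used here.

## 2. Setting

Fix an ultrapower $K$ of $\mathbb R$ and positive infinite integers $a_1,\dots,a_k\in K$. Put $S=S(a_1,\dots,a_k)$. First-order facts about real functions transfer to $K$. For $k=1$, evaluation at $a_1$ identifies $\mathrm{Sk}$ with $S$.

Write $u\preceq v$ if $|u|\le n|v|$ for some $n\in\mathbb N$. Define $\prec$ and $\asymp$ accordingly, and put $O(v)=\{u:u\preceq v\}$. A *class* is an equivalence class of $\asymp$. For a set $X$ of positive elements, $|X|$ is its order type and $\|X\|$ is the order type of the set of classes that meet it. "Increasing" means weakly increasing.

We use four standard facts.

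- **(O1)** Finitely many sequences in well-ordered sets are all increasing along some common subsequence. Hence the image of a product of two well-ordered sets under a map increasing in each variable is well ordered.
- **(O2)** In an ordered abelian group, the monoid generated by a well-ordered set of nonnegative elements is well ordered [N].
- **(O3)** The type of a finite union is at most the natural sum of the types [C]. So a finite union of sets of type $\le\alpha$, where $\alpha\ge1$, has type $<\alpha\cdot\omega$. A finite union of sets of type $<\omega^\beta$ has type $<\omega^\beta$.
- **(O4)** Let $X$ be a nonempty well-ordered set of positive elements in distinct classes. Its nonempty finite sums are ordered lexicographically, with type $\omega^{|X|}$. The difference of two distinct sums is $\asymp$ to an element of $X$.

**Lemma 2.1.**

(a) *$S$ is countable and well ordered, and distinct elements differ by at least $1$.*

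(b) *For $f\in S_{\ge2}$ there are $\beta\in\{2,a_1,\dots,a_k\}$ and $u\in S$ with $\beta^u\le f$ and $\log f\asymp u\log\beta$.*

*Proof.* The set $S_{\ge 2}$ is generated from $2,a_1,\dots,a_k$ by the operations $f+1$, $f+g$, $fg$ and $f^g$. On elements $\ge2$, each operation is increasing in its arguments and at least as large as they are. So Kruskal's theorem [K] shows, as in [E], that $S$ is well ordered. All its elements are integers of $K$.

For (b), use induction on terms. Take $u=1$ for the generators. For $f+1$, and for $f+g$ and $fg$ with $f\ge g$, keep the data of $f$. For $f^g$, replace $u$ by $ug$. ∎

We define the following sets.

- $D$ is the multiplicative monoid generated by the $f^{g-1}$ with $f,g\in S_{\ge2}$, and $L=\log D$.
- $C$ is the multiplicative monoid generated by the $g-1$ with $g\in S_{\ge2}$.
- $L^*$ is the additive monoid generated by the $c\log f$ with $c\in C$, $f\in S_{\ge2}$.
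- $D'=D\cdot\{1,\log a_1,\dots,\log a_k\}$.
- $\Gamma=\{f/g:f,g\in S\}$.

All but the group $\Gamma$ are well ordered, by (O1)–(O3). We have
$$S\subseteq D\subseteq\Gamma,\qquad DD'\subseteq D',\qquad L\subseteq L^*,\qquad CL^*\subseteq L^*.$$
Each element of $C$ is $\asymp$ to an element of $S$. By Lemma 2.1(b), each nonzero element of $L^*$ is $\asymp$ to an element of $D'$.

For $P\ge1$ in $K$, put
$$\mu(P)=\sup_{w>0}\|D\cap[w,wP]\|.$$

## 3. Increasing sequences

In this section and the next, a *group* is a convex additive subgroup of $K$. Groups are totally ordered by inclusion. Let $\langle X\rangle$ be the least group containing $X$, so that $\langle X\rangle\langle Y\rangle=\langle XY\rangle$. A group is *$X$-generated* if it equals $\langle Y\rangle$ for some $Y\subseteq X$, possibly empty.

A *ball of radius $H$* is a coset of the group $H$. Two balls are either disjoint or nested.

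**Definition.** An increasing sequence $(u_n)$ has *width* $H$ if $H$ is a group and, for some $N$, the set $\{u_n-u_N:n\ge N\}$ is a cofinal subset of $H$. Its *ball* is then $u_N+H$.

The condition then holds for every larger $N$. The width and the ball are unique, and they are shared by any mutually cofinal increasing sequence. So we may pass freely to subsequences.

An increasing nonnegative sequence is *doubling* if for every $n$ there is $n'$ with $u_{n'}\ge2u_n$. It then has width $\langle u\rangle:=\langle u_0,u_1,\dots\rangle$. If it is not doubling, then after dropping initial terms we have $0<u_0\le u_n<2u_0$ for all $n$.

**Lemma 3.1.** *Let $(u_n)$ and $(v_n)$ have widths $H$ and $J$.*

(a) *$(u_n+v_n)$ has width $H+J=\max(H,J)$.*

(b) *If both are positive, $(u_nv_n)$ has width $\langle u\rangle J+\langle v\rangle H$.*

(c) *If $(u_n)$ is positive and not doubling, then for large $N$ we have $u_N\notin H$, and $(\log u_n)$ has width $H/u_N$.*

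*Proof.* Part (a) is clear. For (b), the difference $u_nv_n-u_Nv_N$ lies between the maximum and the sum of $u_n(v_n-v_N)$ and $v_n(u_n-u_N)$. For (c), take $N$ large, so that $y_n=(u_n-u_N)/u_N$ satisfies $0\le y_n<1$ for $n\ge N$. Then $u_N\notin H$, and $y_n/2\le\log(u_n/u_N)\le y_n$. ∎

The *cut* of an increasing sequence in a well-ordered set is the initial segment of elements that are $\le$ some term. Cuts are well ordered by inclusion.

**Lemma 3.2.** *Let $X$ be a well-ordered set of positive elements, and let $\Sigma X$ be the additive monoid it generates. Every increasing sequence in $\Sigma X$ has a subsequence that is the termwise sum of finitely many increasing sequences in $X$ and one doubling sequence in $\Sigma X$, possibly zero.*

*Proof.* Use induction on the cut of the sequence $(\sigma_n)$. If it is doubling, there is nothing to prove. Otherwise assume $0<\sigma_0\le\sigma_n<2\sigma_0$.

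Write $\sigma_n=\tau_n+\rho_n$, where $\tau_n\in X$ is the largest summand in a representation of $\sigma_n$. Then $\tau_n\asymp\sigma_n$. Pass to a subsequence along which $(\tau_n)$ and $(\rho_n)$ increase.

If $(\rho_n)$ had the same cut as $(\sigma_n)$, then for every $n$ some $n'$ would satisfy $\sigma_{n'}\ge\rho_{n'}+\tau_0\ge\sigma_n+\tau_0$. Iterating this contradicts the bound $2\sigma_0$. So $(\rho_n)$ has a smaller cut, and the induction hypothesis applies to it. ∎

**Theorem 3.3.** *Every increasing sequence in $S$ has a $D$-generated width.*

*Proof.* Use induction on the cut. The claim holds for doubling sequences, since $S\subseteq D$, and for eventually constant ones.

Call an element of $S$ *irreducible* if it is not a sum of two elements of $S$. Every element is a finite sum of irreducibles. By Lemmas 3.2 and 3.1(a), it suffices to treat an increasing sequence $(u_n)$ of irreducibles whose cut is no larger than the given one.

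We may assume that $u_n<2u_0$ and $u_n\notin\{1,a_1,\dots,a_k\}$. A shortest term for $u_n$ has the form $f_ng_n$ or $f_n^{g_n}$ with $f_n,g_n\in S_{\ge 2}$. Pass to a subsequence along which the form is fixed and $(f_n)$, $(g_n)$ increase. In both cases $f_n,g_n\le u_n/2<u_0$. By induction, $(f_n)$ and $(g_n)$ have $D$-generated widths $H$ and $J$.

In the product case the width is $\langle f\rangle J+\langle g\rangle H$, which is $D$-generated.

In the power case, $g_n\ge g_0+1$ would give $u_n\ge2u_0$. So $g_n=g$ is constant. For $n\ge N$ we have $f_n^{g-1}=u_n/f_n\le2f_N^{g-1}$, and the mean value theorem gives
$$gf_N^{g-1}(f_n-f_N)\le u_n-u_N\le2gf_N^{g-1}(f_n-f_N).$$
So the width is $gf_N^{g-1}H$ for large $N$, which is $D$-generated. ∎

Taking logarithms introduces denominators into the widths. The next definition keeps track of them.

**Definition.** A pair $(c,f)\in C\times S_{\ge2}$ *occurs in* a ball $B$ if $B$ meets $c\log f+L^*$. It is a *witness* of $B$ if, in addition, $c$ does not belong to the radius of $B$.

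An increasing sequence in $L^*$ is *tame* if it has a width $H$ and one of the following holds:

- $H$ is $D'$-generated;
- $H$ is $(c/f)D$-generated for some witness $(c,f)$ of its ball.

**Theorem 3.4.** *Every increasing sequence in $L$ is tame.*

*Proof.* Tameness depends only on the ball. We begin with four observations.

(i) *Doubling sequences and eventually constant sequences in $L^*$ are tame.* Their widths are $D'$-generated.

(ii) *A sum of two tame sequences is tame.* Its width is the larger of the two widths. A witness for the summand of larger width is a witness for the sum, as one sees by adding a late term of the other summand.

(iii) *If $(\lambda_n)$ is positive and tame, and $(g_n)$ is increasing in $S_{\ge2}$, then $((g_n-1)\lambda_n)$ is tame.*

If $(g_n-1)$ is doubling, so is the product. Otherwise let $H$ and $J$ be the widths of $(\lambda_n)$ and $(g_n)$, and put $c'=g_N-1$ for a large $N$. The product has width $c'H+\langle\lambda\rangle J$. The second group is $D'$-generated by Theorem 3.3. So is the first if $H$ is.

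In the remaining case the width is $c'H$, where $H$ is $(c/f)D$-generated for a witness $(c,f)$ of $\lambda_N+H$. The ball of the product is $c'(\lambda_N+H)$, and $(c'c,f)$ is the required witness.

(iv) *If $(u_n)$ is increasing in $S$ and lies in one class, then $(\log u_n)$ is tame.*

If $(u_n)$ is doubling, the width of $(\log u_n)$ is $O(1)=\langle1\rangle$. If $(u_n)$ is neither doubling nor eventually constant, Lemma 3.1(c) and Theorem 3.3 apply, with witness $(1,u_N)$.

We now show that $(\log u_n)$ is tame for every increasing $(u_n)$ in $S$, by induction on the cut of $(u_n)$. By (iv) we may assume $u_0\prec u_1\prec\cdots$. Replacing each $u_n$ by another element of $S$ in its class then gives a mutually cofinal sequence.

By induction on terms, every element of $S$ is $\asymp$ to a product of generators $a_i$ and powers $f^g$ with $f,g\in S_{\ge2}$. So we may assume $\log u_n\in\Sigma X$, where
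$$X=\{\log a_1,\dots,\log a_k\}\cup\{g\log f:f,g\in S_{\ge2}\}.$$
By Lemma 3.2, (i) and (ii), it suffices to treat a sequence $g_n\log f_n\le\log u_n$ with $(f_n)$ and $(g_n)$ increasing and $g_n\log f_n<2g_0\log f_0$. Since $g_n\ge2$, we get $f_n<f_0^{g_0}\le u_0$. By induction $(\log f_n)$ is tame. Now apply (iii) with $g_n+1$ in place of $g_n$.

Finally, $L$ is generated by the elements $(g-1)\log f$. The theorem follows from Lemma 3.2, (O1) and (i)–(iii). ∎

**Lemma 3.5.** *Let $B$ be a ball of radius $H$.*

(a) *As $(c,f)$ ranges over the witnesses of $B$, the quotient $c/f$ lies in finitely many classes.*

(b) *As $(c,f)$ ranges over the pairs occurring in $B$, $\log(f/c)$ lies in finitely many cosets of $H$.*

*Proof.* If either statement fails, choose $c_n\log f_n+\rho_n\in B$ with $\rho_n\in L^*$, giving pairwise distinct classes or cosets respectively. By (O1), assume that $(c_n)$, $(f_n)$ and $(\rho_n)$ increase. Then $H$ contains $c_1\log f_1-c_0\log f_0$. Hence it contains both
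$$(c_1-c_0)\log2\qquad\text{and}\qquad c_0\log(f_1/f_0).$$
In (a), we have $c_1\ge2c_0$ or $f_1\ge2f_0$. So $c_0\in H$, a contradiction.

In (b), since $c_0\ge1$, both $\log(c_1/c_0)$ and $\log(f_1/f_0)$ lie in $H$. This is again a contradiction. ∎

## 4. From widths to ordinals

Let $(X,Z)$ be either $(S,\{0\})$ or $(L,O(1))$. A *limit ball* is the ball of an increasing sequence in $X$ whose width strictly contains $Z$.

If $B'\subsetneq B$ are limit balls, then $B'$ has a strict upper bound in $B$, so it comes from a smaller cut. We can therefore define
$$\operatorname{rk}B=\sup\{\operatorname{rk}B'+1: B'\subsetneq B\text{ a limit ball}\}.$$

**Lemma 4.1.** *Let $Y\subseteq X$. If all limit balls of sequences from $Y$ have rank $<\rho$, then the image of $Y$ in $K/Z$ has type $<\omega^{1+\rho}$.*

*Proof.* Let $W\subseteq X$ consist of elements distinct modulo $Z$ and have type $\omega^{1+\alpha}$. As $W$ is countable, it has a cofinal increasing sequence, whose ball $B$ is a limit ball. It suffices to show $\operatorname{rk}B\ge\alpha$, which we do by induction on $\alpha$.

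The ball $B$ contains a final segment of $W$, again of type $\omega^{1+\alpha}$. For $\beta<\alpha$, this has a proper initial segment of type $\omega^{1+\beta}$. The ball $B'$ of that initial segment meets $B$ and omits the later elements of $W$. Hence $B'\subsetneq B$, and $\operatorname{rk}B>\operatorname{rk}B'\ge\beta$. ∎

**Proposition 4.2.** *For $P\ge1$ we have $|S\cap[1,P]|<\omega^{1+\mu(P)+1}$.*

*Proof.* By Theorem 3.3, the radius $H$ of a limit ball of $S$ is $D$-generated. So $\|D\cap H\|$ decreases strictly on passing to a smaller limit ball, and therefore bounds the rank. For a sequence in $[1,P]$ we have $P\notin H$, so $\|D\cap H\|\le\mu(P)$. Apply Lemma 4.1. ∎

From now on, limit balls are those of $(L,O(1))$. Classes of $D$ correspond to elements of $L$ modulo $O(1)$. A sequence in an interval of length $\preceq Q$ cannot have $Q$ in its width. So Lemma 4.1 gives the following.

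**Corollary 4.3.** *Let $Q\ge1$, and suppose that every limit ball whose radius omits $Q$ has rank $<\rho$. Then $\|D\cap[w,wP]\|<\omega^{1+\rho}$ whenever $\log P\preceq Q$.*

We attach two ordinals to a limit ball $B$ of radius $H$. Let $N(B)$ be the set of $y\in H$ such that

- $y\in(c/f)D$ for some witness $(c,f)$ of $B$, and
- $y\succ v$ for all $v\in D'\cap H$.

Put
$$\xi(B)=\|D'\cap H\|,\qquad\nu(B)=\|N(B)\|.$$
By Lemma 3.5(a), the classes of $N(B)$ are those of a finite union of sets $qD\cap N(B)$. In particular, $\nu(B)$ is an ordinal.

**Proposition 4.4.** *If $B'\subsetneq B$ are limit balls, then $(\xi(B'),\nu(B'))$ is lexicographically smaller than $(\xi(B),\nu(B))$. Consequently, if ordinals $\nu_\xi$ satisfy $\nu(B')<\nu_{\xi(B')}$ for all limit balls $B'\subseteq B$, then*
$$\operatorname{rk}B<\sum_{1\le\xi\le\xi(B)}\nu_\xi .$$

*Proof.* Let $H'\subsetneq H$ be the radii. Clearly $\xi(B')\le\xi(B)$. Suppose equality holds, so that $D'\cap H'=D'\cap H$.

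Each $c\in C$ is $\asymp$ to an element of $D'$, so $c\notin H'$ implies $c\notin H$. Thus every witness of $B'$ is a witness of $B$, and $N(B')\subseteq N(B)\cap H'$.

Moreover, $H$ is not $D'$-generated. By Theorem 3.4, it is $(c/f)D$-generated for a witness $(c,f)$ of $B$. So $N(B)$ has an element outside $H'$, and $\nu(B')<\nu(B)$.

For the last assertion, the ordinal $\sum_{1\le\xi<\xi(B')}\nu_\xi+\nu(B')$ is strictly increasing in $B'$. It therefore bounds the rank of $B'$. ∎

**Theorem 4.5 (window inequality).** *For every $P\ge1$,*
$$\mu(e^P)\le\omega^{(\mu(P)\cdot\omega)^2}.$$

*Proof.* Let $B$ be a limit ball whose radius $H$ omits $P$. The classes of $D'\cap H$, and those of $N(B)$, are covered by finitely many sets $qD\cap[1,P]$. By (O3), both $\xi(B)$ and $\nu(B)$ are $<\mu(P)\cdot\omega$. Proposition 4.4 gives $\operatorname{rk}B<(\mu(P)\cdot\omega)^2$. Apply Corollary 4.3. ∎

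## 5. One variable: proof of Theorem A

Here $k=1$, $a_1=x$ and $S=\mathrm{Sk}$. We use one result of Berarducci and Mamino [BM, Theorems 9.2 and 9.4]:

**(G)** *Every infinite element of $\Gamma$ is $\succeq x$.*

It gives $\mu(x)\le2$. Skolem's conjecture already follows from this, Theorem 4.5 and Proposition 4.2. The exact values need a closer look at the first two exponential heights.

### 5.1. Small functions

Define two sequences, starting at index $0$:
$$(s_j)=(\log x,\ x,\ x\log x,\ x^2,\ x^2\log x,\dots),\qquad (h_j)=(x,\ 2^x,\ x^x,\ 2^{x^2},\ x^{x^2},\dots).$$
Thus $h_{2d-1}=2^{x^d}$, $h_{2d}=x^{x^d}$ and $\log h_j\asymp s_j$.

**Lemma 5.1.**

(a) *$S_{<h_{j+1}}=\{f\in S:\log f\preceq s_j\}$, and $\|S_{<h_{j+1}}\|\ge\omega^{j+1}$.*

(b) *If $f,h\in S$, $h\ge2$ and $f<2^h$, then $f<2^{xu}$ for some $u\in S_{<h}$.*

(c) *Each $f\in S$ with $\log f\preceq x$ is a finite sum of terms $p^xx^d$, where $p\ge1$ and $d\ge0$ are in $\mathbb N$. Each $f\in D$ with $\log f\preceq x$ is $\asymp$ to such a term.*

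*Proof.* A Skolem function is constant or $\ge x$. So if $f,g\ge2$ and $f^g$ is polynomially bounded, then $g$ is constant. By induction on terms, polynomially bounded Skolem functions lie in $\mathbb N[x]$.

If $f,g\ge2$ and $g\log f\preceq x$, then either $g$ is constant, or $f$ is constant and $g$ is linear. Induction on terms now gives (c) for $S$. In both cases $f^{g-1}$ is $\asymp$ to an element of $S$, which gives (c) for $D$.

For (a) and (b), assume $f\ge2$ and take $\beta,u$ from Lemma 2.1(b). If $f<2^h$, then $u<h$ and $\log f\preceq u\log x\prec xu$. This proves (b).

If $f<h_{j+1}$, then $u$ is a polynomial, say of degree $d$. As $\beta^{x^d}\le f$, the function $\beta^{x^d}$ is one of $2,h_0,\dots,h_j$. Thus $\log f\preceq s_j$. The converse is clear. The products $h_0^{n_0}\cdots h_j^{n_j}$ give a set of classes of type $\omega^{j+1}$. ∎

**Lemma 5.2.** *If $\log P\preceq s_j$, then $\|D\cap[w,wP]\|<\omega^{j+1}$ for every $w>0$.*

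*Proof.* By (G), an element of $\Gamma$ between two integer powers of $x$ is $\asymp$ to an integer power of $x$. By Theorem 3.4, the radius of a limit ball is generated by elements of $\Gamma\cup\Gamma\log x$. If it omits $s_j$, it is therefore one of $O(s_0),\dots,O(s_{j-1})$. Such balls have rank $<j$. Apply Corollary 4.3. ∎

### 5.2. Climbing the tower

Say that $h\in S$ has *index* $\lambda$, where $\lambda$ is a limit ordinal, if:

- **(I1)** $h>x$ and $S_{<h}$ is closed under products, and hence under sums;
- **(I2)** $\mu(P)<\lambda$ for every $P\in S_{<h}$;
- **(I3)** $\|S_{<h}\|\ge\lambda$.

**Lemma 5.3.** *If $h$ has index $\lambda$, then $o(h)=\omega^\lambda$. If moreover $\lambda=\omega^{\omega^\gamma}$ with $\gamma\ge1$, then $2^h$ has index $\omega^\lambda$.*

*Proof.* Proposition 4.2 and (I2) give $o(h)\le\omega^\lambda$. The reverse inequality follows from (I1), (I3) and (O4).

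By Lemma 5.1(b), the functions $2^{xu}$ with $u\in S_{<h}$ are cofinal in $S_{<2^h}$. They are closed under products, which gives (I1) for $2^h$. They lie in distinct classes and have type $o(h)=\omega^\lambda$, which gives (I3).

Finally, $\lambda>\omega$ and the ordinals below $\lambda$ are closed under multiplication. So Theorem 4.5 gives $\mu(e^{xu})<\omega^\lambda$ for $u<h$. This is (I2). ∎

**Proposition 5.4.**

(a) *For $n\ge1$, the function $2^{(n+1)^x}$ has index $\omega^{\omega^2\cdot(n-1)+\omega}$.*

(b) *For $j\ge2$, the function $2^{h_j}$ has index $\omega^{\omega^{j+1}}$.*

*Proof.* By Lemma 5.1, the functions $2^Q$ are cofinal in the segment concerned, where $Q$ ranges over $\{n^xx^d:d\in\mathbb N\}$ in (a) and over $S_{<h_j}$ in (b). This gives (I1). For (I2) it suffices to bound $\mu(e^Q)$ for these $Q$.

**(I2) in case (a).** Let $Q=n^xx^d$, and let $B$ be a limit ball whose radius omits $Q$. By Lemma 5.1(c), the classes of $D'$ below $Q$ are represented by elements $p^xx^i$ and $p^xx^i\log x$. So $\xi(B)\le\omega\cdot(n-1)+2d$.

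If $\xi(B)$ is a successor, any $y\in N(B)$ satisfies $p^xx^i\prec y\prec p^xx^{i+1}$ for some $p,i$. As $y$ is $\asymp$ to an element of $\Gamma$, this contradicts (G). So $\nu(B)=0$.

If $\xi(B)$ is a limit, then $\nu(B)<\omega^2$ by Lemma 5.2 and (O3), since $N(B)\subseteq[1,Q]$ and $\log Q\preceq s_1$.

Apply Proposition 4.4 with $\nu_\xi=1$ at successors and $\nu_\xi=\omega^2$ at limits. It gives $\operatorname{rk}B<\omega^2\cdot(n-1)+2d$. By Corollary 4.3,
$$\mu(e^Q)\le\omega^{1+\omega^2\cdot(n-1)+2d}<\omega^{\omega^2\cdot(n-1)+\omega}.$$

**(I2) in case (b).** Let $Q\in S_{<h_j}$, and let $B$ be a limit ball whose radius $H$ omits $Q$. Lemmas 5.1(a) and 5.2 give $\|D'\cap[1,Q]\|<\omega^j$. So $\xi(B)\le\omega^{j-1}\cdot r$ for a positive integer $r$ depending only on $Q$.

Write $\xi(B)=\eta+\omega^i$, where $i$ is the last exponent in its Cantor normal form. Let $v\in D'\cap H$ represent the class in position $\eta$. The classes of $D'\cap H$ from $v$ onwards have type $\omega^i$. On the other hand, $vS_{<h_{i+1}}\subseteq D'$ has a set of classes of type at least $\omega^{i+1}$. So $vu\notin H$ for some $u\in S_{<h_{i+1}}$.

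Hence $N(B)\subseteq[v,vu]$ with $\log u\preceq s_i$. Lemma 5.2 and (O3) give $\nu(B)<\omega^{i+1}$.

We may therefore take $\nu_\xi=\omega^{i+1}$ when $\xi$ has last exponent $i$. The sums $T_i=\sum_{1\le\xi\le\omega^i}\nu_\xi$ satisfy
$$T_0=\omega,\qquad T_{i+1}=T_i\cdot\omega+\omega^{i+2},$$
so $T_i\le\omega^{i+1}\cdot2$. Proposition 4.4 gives $\operatorname{rk}B<T_{j-1}\cdot r\le\omega^j\cdot2r$. Thus $\mu(e^Q)\le\omega^{\omega^j\cdot2r}<\omega^{\omega^{j+1}}$.

**A construction for (I3).** Let $i$ be odd and put $s=s_i$, so that $s\in S$ and $h_i=2^s$. Fix an integer $r\ge2$. Let $\Phi$ consist of $1$ and all functions
$$f=(rN)^s+\sum_{(r-1)N<p<rN}v_p\,p^s\qquad(2\le N\in\mathbb N,\ v_p\in S_{<h_i}).$$
Since $\log v_p\prec s$, we have $f\asymp(rN)^s$, and for fixed $N$ these functions are ordered lexicographically by their coefficients.

By Lemma 5.1(a) and (O4), $o(h_i)\ge\omega^{\omega^i}$. So the functions with a given $N$ have type at least $\omega^{\omega^i\cdot(N-1)}$, and $|\Phi|\ge\omega^{\omega^{i+1}}$. Distinct coefficients differ by at least $1$, so for $f<f'$ in $\Phi$ we have
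$$\log f'\preceq s,\qquad \log f'-\log f\succeq(1-1/r)^s.\tag{1}$$

Let $G\subseteq S_{\ge2}$ and a real $\kappa>1$ be such that $g'/g\ge\kappa^s$ for all $g<g'$ in $G\cup\{1\}$. Choose $r$ with $\kappa(1-1/r)>1$, and consider the Skolem functions
$$\prod_{g\in G}f_g^{\,g}\qquad(f_g\in\Phi,\ f_g=1\text{ for all but finitely many }g).\tag{2}$$
Compare two families $(f_g)$, and let $g'$ be the largest index at which they differ. By (1), this index contributes $\succeq g'(1-1/r)^s$ to the difference of the logarithms. That quantity is $\succ gs$ for every $g<g'$ in $G\cup\{1\}$. So it is infinite and dominates all the other contributions.

The products (2) therefore lie in distinct classes and are ordered lexicographically. Their type is
$$|\Phi|^{|G|}\ge\omega^{\omega^{i+1}\cdot|G|}.$$

**(I3) in case (b).** If $j$ is even, take $i=j-1$ and $G=\{h_i^p:p\ge1\}$, of type $\omega$. If $j$ is odd, take $i=j-2$ and $G=\{h_i^ph_{i+1}^q:p,q\in\mathbb N\}\setminus\{1\}$, of type $\omega^2$. In both cases $\kappa=2$ works. The products (2) are below $2^{h_j}$, and they have type at least $\omega^{\omega^{j+1}}$.

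**(I3) in case (a).** Take $i=1$, $\kappa=1+1/n$ and $G=\{2^x,\dots,n^x\}$, which is empty if $n=1$. The products (2) have logarithms $\preceq xn^x$. Multiply them by the functions $2^{x^2n^xv}$ with $v\in\mathbb N[x]$. The resulting functions are below $2^{(n+1)^x}$, lie in distinct classes, and have type at least $\omega^{\omega^2\cdot(n-1)}\cdot\omega^\omega$. ∎

**Proof of Theorem A.** Part 4 follows from Proposition 5.4(a) and Lemma 5.3.

In particular, $E_2(x)$ has index $\omega^\omega=\omega_2$. By Lemma 5.3, $E_n(x)$ has index $\omega_n$ for all $n\ge2$. This proves part 1, since the cases $n=0,1$ concern only constants and polynomials.

Similarly, Proposition 5.4(b) and Lemma 5.3 give
$$o(E_n(h_j))=\omega_{n+2}(j+1)\qquad(n\ge1,\ j\ge2).$$
Parts 2 and 3 follow, because $E_n(x^d)=E_{n-1}(h_{2d-1})$ and $x^{x^d}=h_{2d}$. ∎

## 6. Several variables: proof of Theorem B

Write $\exp_n$ and $\log_n$ for iterates. For positive infinite $u$, let $V(u)=\langle\exp_n(u):n\in\mathbb N\rangle$. This is a convex subring closed under $\exp$.

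Let $V_1\subsetneq\dots\subsetneq V_m$ be the distinct rings $V(a_j)$. Put $V_0=O(1)$ and $S_i=S\cap V_i$. Then $S_i$ is generated by $1$ and the $a_j$ in $V_i$. Since $f^{g-1}\ge\max(f,g)$ for $f,g\in S_{\ge2}$, the set $D\cap V_i$ is the monoid $D$ attached to $S_i$.

Call level $i$ *gapped* if there is $P$ with $V(P)=V_i$ such that every ratio of two elements of $S_i$ either lies in $V_{i-1}$ or exceeds $P$. Put $n_i=1$ if level $i$ is gapped, and $n_i=2$ otherwise. Write $\theta^+$ for the least $\varepsilon$-number greater than $\theta$.

### 6.1. Each level adds at most two $\varepsilon$-numbers

Put $V=V_{m-1}$, and let $b$ be the least generator outside $V$. Elements of $D\setminus V$ are $\ge b$, and elements of $D'\setminus V$ are $\ge\log b$. Put
$$\mu^-(P)=\sup_{w>0}\|D\cap V\cap[w,wP]\|.$$

**Lemma 6.1.** *Let $1\le P\le\log b$, and let $\eta$ be an $\varepsilon$-number with $\mu^-(P)<\eta$. Then every limit ball whose radius omits $P$ has rank $<\eta$.*

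*Proof.* Let $B$ be such a ball, of radius $H$. We use induction on its cut in $L$. The set $D'\cap H$ is covered by finitely many multiples of $D\cap V\cap[1,P]$, so $\xi(B)<\eta$.

Let $(c,f)$ be a witness of some limit ball $B'\subseteq B$. Then $c$ is infinite and $(c,f)$ occurs in $B$. We shall find one ordinal $\alpha<\eta$ that bounds
$$\|D\cap[f/c,\,Pf/c]\|\tag{3}$$
for all these pairs.

If $f\in V$, then $Pf/c<b$, so (3) is at most $\mu^-(P)$.

Now consider the pairs with $f\notin V$. By Lemma 3.5(b), the logarithms of their windows are contained in finitely many intervals
$$I=[\log(f_0/c_0)-P,\ \log(f_0/c_0)+2P],$$
where each $(c_0,f_0)$ is one of these pairs. Since $P\le\log b\le\log f_0$, the elements of $I$ are at most $3\log f_0$. Every element of $B$ exceeds $c_0\log f_0-P>3\log f_0$.

So limit balls of sequences from $L\cap I$ have smaller cuts than $B$, and their radii omit $P$. By induction they have rank $<\eta$. By Lemma 4.1, $L\cap I$ has type $<\omega^{1+\eta}=\eta$ modulo $O(1)$. As there are finitely many $I$, we obtain $\alpha$, and we may take $\alpha\ge1$.

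Now $\nu(B')<\alpha\cdot\omega$ for all limit balls $B'\subseteq B$. Proposition 4.4 gives $\operatorname{rk}B<\alpha\cdot\omega\cdot\xi(B)<\eta$. ∎

**Proposition 6.2.** *Let $\theta_m=\varepsilon_{n_1+\dots+n_m-1}$. Then $\mu(P)<\theta_m$ for all $P\ge1$ in $V_m$. Hence $|S|\le\theta_m$.*

*Proof.* Use induction on $m$. Put $\theta=\theta_{m-1}$ if $m\ge2$, and $\theta=\omega$ if $m=1$. Then $\mu^-(P)<\theta$ for $P\in V$. For $m\ge2$ this is the induction hypothesis for $S_{m-1}$, and for $m=1$ we have $\mu^-=1$. It follows that $\|D\cap V\|\le\theta$, so $\mu^-(P)\le\theta$ for all $P$.

Suppose level $m$ is not gapped, so that $\theta_m=\theta^{++}$. Lemma 6.1 with $P=\log b$ and $\eta=\theta^+$, together with Corollary 4.3, gives $\mu(b)\le\theta^+$. By Theorem 4.5, $\mu(\exp_n b)<\theta^{++}$ for all $n$.

Suppose level $m$ is gapped, so that $\theta_m=\theta^+$. Limit balls of radius strictly contained in $V$ have rank $<\theta$. Indeed, there are none if $m=1$, and otherwise Lemma 6.1 applies with $\eta=\theta$ and a suitable $P\in V$. So limit balls of radius contained in $V$ have rank $\le\theta$.

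Choose $P$ as in the definition of a gapped level. We may decrease it so that $P\le\log b$. By Theorem 3.4, the radius of a limit ball is generated by elements of $D'\cup\Gamma$. If it omits $P$, these elements lie in $V$, so the radius is contained in $V$. Corollary 4.3 gives $\mu(e^P)\le\omega^{\theta+1}<\theta^+$. By Theorem 4.5, $\mu(\exp_nP)<\theta^+$ for all $n$.

The bound on $|S|$ follows from Proposition 4.2. ∎

### 6.2. Counting the levels that are not gapped

**Proposition 6.3.** $n_1+\dots+n_m\le k$.

Regard $K$ as a model of the theory $T$ of the real field with restricted analytic functions and $\exp$. Call a subfield of $K$ *analytic* if it contains $\mathbb R$, is real closed, and is closed under the restricted analytic functions. Such a field contains the exponentials of its finite elements and the logarithms of its positive elements $\asymp1$.

We use the following published results.

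- **(M1)** $T$ is o-minimal [DM, DMM]. So definable closure $\operatorname{dcl}$ is a pregeometry whose closed sets are the elementary substructures. Here $\operatorname{dcl}(\emptyset)=\mathbb R$.
- **(M2)** An analytic subfield closed under $\exp$ and $\log$ is an elementary substructure [DMM, §4].
- **(M3)** Let $A$ be analytic, and suppose $y>0$ is not $\asymp$ to any element of $A$. Then each positive element of the analytic field generated by $A$ and $y$ is $\asymp vy^q$ for some positive $v\in A$ and $q\in\mathbb Q$ [DMM, §3].
- **(M4)** Let $F\models T$, and let $U$ be a convex subring of $F$ closed under $\exp$, with maximal ideal $\mathfrak m$. If $M$ is maximal among the elementary substructures of $F$ contained in $U$, then $U=M+\mathfrak m$ [DLe, §2]. The ring $U$ is $T$-convex, as required there, because definable real functions of one variable are eventually bounded by iterates of $\exp$ [DM].

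Write $u>M$ if $u$ exceeds every element of $M$. The next proof adapts the extension argument of [DMM, §4].

**Lemma 6.4.** *Let $M$ be an elementary substructure of $K$, let $b>M$, and let $y_1,\dots,y_r\in\operatorname{dcl}(M,b)$ be positive. There is $n$ such that every ratio of two Skolem terms in $y_1,\dots,y_r$ that is $>M$ exceeds $\log_nb$.*

*Proof.* Fix $t>M$. Then also $\log t>M$. Call an analytic field $A\supseteq M\cup\{t\}$ *good* if:

1. $\log u\in A+\mathbb Q\log t$ for every positive $u\in A$;
2. every $u\in A$ with $u>M$ exceeds $t^q$ for some rational $q>0$.

By (M3), the analytic field generated by $M$ and $t$ is good. Unions of chains of good fields are good.

Let $A$ be good, and let $\gamma\in A$ with $e^\gamma\notin A$. We show that the analytic field $A'$ generated by $A$ and $e^\gamma$ is good.

Suppose that $e^\gamma\asymp u$ for some positive $u\in A$. Write $\log u=\delta+q\log t$ with $\delta\in A$ and $q\in\mathbb Q$. Then $\gamma-\delta\in q\log t+O(1)$, and condition 2 forces $q=0$. So $e^\gamma=ue^{\gamma-\delta}\in A$, a contradiction.

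Thus (M3) applies. For every positive $u\in A'$ it gives
$$\log u=\delta+q\log t+w,\qquad\delta\in A,\quad q\in\mathbb Q,\quad w\in A'\text{ finite}.$$
This proves condition 1. Now suppose $u>M$, so that $\log u>M$. If $|\delta|>M$, then $\delta\succ\log t$ by condition 2 for $A$. Otherwise $q>0$ and $\delta+w\prec\log t$. In both cases $\log u\succeq\log t$, which proves condition 2.

It follows that the least analytic field $A(t)$ containing $M\cup\{t\}$ and closed under $\exp$ is good. The fields $A_n=A(\log_nb)$ increase with $n$, and their union is closed under $\log$ by condition 1. By (M2), the union contains $\operatorname{dcl}(M,b)$. Choose $n$ with $\log y_1,\dots,\log y_r\in A_n$.

The set $\exp(A_n)\subseteq A_n$ contains $1,y_1,\dots,y_r$ and is closed under products and powers. It is also closed under sums, since $\log(u+v)=\log u+\log(1+v/u)$ and $1+v/u\asymp1$ for $0<v\le u$. So all the ratios in question lie in $A_n$. By condition 2, those that are $>M$ exceed $\log_{n+1}b$. ∎

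*Proof of Proposition 6.3.* Let $F=\operatorname{dcl}(a_1,\dots,a_k)$. Choose a chain $\mathbb R=M_0\subseteq M_1\subseteq\dots\subseteq M_m$ in which $M_i$ is maximal among the elementary substructures of $F$ contained in $V_i$.

Fix $i\ge1$, and let $\mathfrak m_i$ be the maximal ideal of $V_i$. By (M4), for each $a_j\in V_i$ there is $a'_j\in M_i$ with $a_j-a_j'\in\mathfrak m_i$. In particular, $M_i$ is cofinal in $V_i$.

So the $\operatorname{dcl}$-dimensions $\dim(M_i/M_{i-1})$ are at least $1$, and their sum is at most $k$. It suffices to show that level $i$ is gapped when this dimension is $1$.

In that case $M_i=\operatorname{dcl}(M_{i-1},b')$, where $b'=a'_j$ for a generator $a_j$ of level $i$. We have $b'>M_{i-1}$. On elements $\ge1$ of $V_i$, sums, products and powers respect congruence modulo $\mathfrak m_i$, because their partial derivatives lie in $V_i$. So replacing the $a_j\in V_i$ by the $a'_j$ does not change the class of any Skolem term in them.

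Since $M_{i-1}$ is cofinal in $V_{i-1}$, Lemma 6.4 gives $n$ such that every ratio of elements of $S_i$ outside $V_{i-1}$ is $\succeq\log_nb'$. Thus level $i$ is gapped, with $P=\log_{n+1}b'$. ∎

### 6.3. Lower bounds

**Lemma 6.5.**

(a) *The ordinals $|S_1|<\dots<|S_m|$ are $\varepsilon$-numbers.*

(b) *Suppose $b,bz\in S$, where $b,z$ are positive infinite and $V_{i-1}\subsetneq V(z)\subsetneq V(b)=V_i$. Then $|S_i|\ge|S_{i-1}|^{++}$.*

*Proof.* Let $a$ be a generator in $V_1$.

(a) The powers $a^u$ with $u\in S_i$ lie in distinct classes, and their nonempty finite sums lie in $S_i$. By (O4), $\omega^{|S_i|}\le|S_i|$. Also, $S_{i-1}$ is a proper initial segment of $S_i$.

(b) Put $w_0=b$. Let $W_0=\{bz\}$ if $i=1$, and $W_0=\{ba^u:u\in S_{i-1}\}\cup\{bz\}$ if $i\ge2$. Thus $|W_0|$ is $1$ or $|S_{i-1}|+1$ respectively. Define
$$w_{n+1}=(bw_n)^b,\qquad W_{n+1}=\{(bw_n+\sigma)^b:\sigma\text{ a nonempty finite sum from }W_n\}.$$

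We claim that the ratios $u/w_n$, for $u\in W_n$, are infinite, lie in distinct classes, and are bounded by some $z_n\in V(z)$. This holds for $n=0$ with $z_0=z$. If it holds for $n$, then $\sigma/w_n\le z_n^2$, and since $b\succ z_n^4$,
$$\log\frac{(bw_n+\sigma)^b}{w_{n+1}}=b\log\Bigl(1+\frac{\sigma}{bw_n}\Bigr)=\frac{\sigma}{w_n}+\text{an infinitesimal}.$$
By (O4), the claim holds for $n+1$ with $z_{n+1}=\exp(z_n^2)$, and $|W_{n+1}|=\omega^{|W_n|}$. Hence $\sup_n|W_n|=|S_{i-1}|^+$.

Since $\log w_n\le(2b)^n\log b$, all the sets $W_n$ lie below $2^{2^b}\in S_i$. So a proper initial segment of $S_i$ has type at least $|S_{i-1}|^+$. Now apply (a). ∎

**Proof of Theorem B.** By Lemma 6.5(a) and Proposition 6.2, we have $|S|=\varepsilon_{j-1}$ with $m\le j\le n_1+\dots+n_m$. This sum is at most $2m$ by definition, and at most $k$ by Proposition 6.3.

Conversely, let $m\le j\le\min(k,2m)$. In a nonprincipal ultrapower of $\mathbb R$ over $\mathbb N$, countable saturation provides infinite integers $z_1,b_1,\dots,z_m,b_m$ of strictly increasing levels. Take the $j$ generators
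$$b_1,\dots,b_m,\qquad b_1z_1,\dots,b_{j-m}z_{j-m}.$$
They lie in $m$ levels. Lemma 6.5 gives $|S|\ge\varepsilon_{j-1}$, and the upper bound for $j$ generators gives equality. Adding the redundant generators $b_1+1,\dots,b_1+(k-j)$ brings their number to $k$. ∎
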